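\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\numberwithin{equation}{section}
\newtheorem*{coro}{Corollary}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{thm}{Theorem}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tD}{{\widetilde{\mathcal D}}}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lb}{{\mathfrak b}}
\newcommand{\Lt}{{\mathfrak t}}
\newcommand{\Ln}{{\mathfrak n}}
\newcommand{\Ll}{{\mathfrak l}}
\newcommand{\tg}{{\tilde{\mathfrak g}}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\tk}{{\mathbf k}}
\newcommand{\Ql}{{\mathbb Q}_\ell}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\rs}{{\mathrm{rs}}}
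\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\For}{For}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Springer fibres and irreducible representations]
{Springer fibres and the irreducible representations of reductive Lie algebras in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the number of irreducible representations with a given
$p$-character $\xi$ of the Lie algebra of a connected reductive group,
for every prime $p$. If $\xi$ is nilpotent, the blocks are indexed by
the Weyl group orbits of weights modulo $p$. The number of irreducible
representations in the block of $\lambda$ is the dimension of the
invariants of the stabilizer of $\lambda$ in the cohomology of the
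Springer fibre of $\xi$. For $p$ larger than the Coxeter number this
count, conjectured by Lusztig, is due to Bezrukavnikov, Mirkovi\'c and
Rumynin. For symplectic Lie algebras in characteristic 2 we deduce a
closed formula.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Lg$ be the Lie algebra of a connected reductive group $G$, the
ground field being algebraically closed of characteristic $p>0$. Every
irreducible representation of $\Lg$ has a $p$-character $\xi\in\Lg^*$,
and those with a given $\xi$ are the simple modules of a finite
dimensional algebra $U_\xi$. Lusztig \cite{Lu} conjectured that they
are counted by the cohomology of the Springer fibre $\cB_\xi$. When $p$
exceeds the Coxeter number $h$, Bezrukavnikov, Mirkovi\'c and Rumynin
\cite{BMR1,BMR2} prove this by means of a derived equivalence. When
$p\leq h$, the number is known for special classes of $\xi$, such as
those of standard Levi form \cite{FP,Ja1} and, under restrictions on
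$p$, the subregular ones \cite{Ja2}. We know of no general result in
this range. The blocks of $U_\xi$ were predicted by Humphreys \cite{Hu}
and determined by Brown and Gordon \cite{BG} under hypotheses which
exclude the bad primes. These hypotheses are somewhat weakened in
\cite{We}.

In bad characteristic the nilpotent elements of $\Lg^*$, introduced by
Kac and Weisfeiler \cite{KW}, have a Springer theory of their own. For
classical groups in characteristic 2, Xue constructs the Springer
correspondence for $\Lg^*$ in \cite{X1} and computes it in terms of
symbols in \cite{X2}. We show that Springer theory for $\Lg^*$ counts
the irreducible representations of $\Lg$ for all $G$, all $p$ and all
$\xi$ (Theorem \ref{main}). For nilpotent $\xi$ the result reads as
follows. The blocks of $U_\xi$ correspond to the orbits of the Weyl
group $\bW$ on the weights modulo $p$, and the block of $\lambda$ has
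exactly
$$\dim H^*(\cB_\xi)^{\bW_\lambda}$$
simple modules, where $\bW_\lambda$ is the stabilizer of $\lambda$. We
also determine how the centralizer of $\xi$ permutes these modules, up
to isomorphism of permutation representations. For $\mathfrak{sp}(2n)$
in characteristic 2 the total number is given by a product formula
(Theorem \ref{thm-sp}).

\section{Recollections and outline}

\subsection{}
We fix an algebraically closed field $\tk$ of characteristic $p>0$ and
a connected reductive group $G$ over $\tk$. We also fix a prime
$\ell\geq5$ different from $p$. Cohomology has coefficients in $\Ql$
and Tate twists are trivialized. Direct images of complexes are derived.

Let $B$ be a Borel subgroup with maximal torus $T$ and unipotent
radical $U_B$. Their Lie algebras are $\Lb,\Lt,\Ln$, and the roots of
$B$ are the negative ones. Let $N$ be the number of positive roots,
$r=\dim T$ and $d=\dim G=2N+r$. We choose root vectors $e_\alpha$ with
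$[e_\alpha,e_{-\alpha}]=h_\alpha=d\alpha^\vee(1)$. Let $X(T)$ be the
character group of $T$ and put $\Lambda=X(T)/pX(T)\subset\Lt^*$.

The dot action of $\bW$ on $\Lt^*$ is
$w\cdot\lambda=w\lambda+(w\rho-\rho)$, where $\rho$ is half the sum of
the positive roots. It preserves $\Lambda$. We write $\bW_\lambda$ for
the stabilizer of $\lambda$ under the dot action. Define
$\wp:\Lt^*\to\Lt^*$ by
$$\wp(\lambda)(y)^p=\lambda(y)^p-\lambda(y^{[p]}),\qquad y\in\Lt.$$
This map is additive and surjective with kernel $\Lambda$, and
$\wp(w\cdot\lambda)=w\,\wp(\lambda)$.

\subsection{}
Let $U$ be the enveloping algebra of $\Lg$. It is free of rank $p^d$
over the central subalgebra $Z_p$ generated by the elements
$y^p-y^{[p]}$, $y\in\Lg$. Put $\bS=\Spec Z_p$. This is the Frobenius
twist $\Lg^{*(1)}$. We identify its closed points with the elements
$\xi\in\Lg^*$ by $y^p-y^{[p]}\mapsto\xi(y)^p$. The fibre of $U$ at
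$\xi$ is $U_\xi$.

\subsection{}\label{fibres}
Let $\cB$ be the variety of Borel subgroups. For $B'\in\cB$ we write
$\Lb'\supset\Ln'$ for the Lie algebras of $B'$ and of its unipotent
radical, and we identify $\Lb'/\Ln'$ with $\Lt$ in the canonical way.
Put
$$\tg^*=\{(\xi,B')\in\Lg^*\times\cB\mid\xi(\Ln')=0\}=G\times^B\Ln^\perp.$$
Let $\varphi:\tg^*\to\Lg^*$ be the projection and
$\cB_\xi=\varphi^{-1}(\xi)$. Let $\nu(\xi,B')\in\Lt^*$ be the linear
form induced by $\xi$ on $\Lb'/\Ln'$. For $\lambda\in\Lt^*$ we set
$$\cB_{\xi,\lambda}=\{B'\in\cB_\xi\mid\nu(\xi,B')=\wp(\lambda)\}.$$
Since $\cB_\xi$ is projective, this is a union of connected components
of $\cB_\xi$. One calls $\xi$ nilpotent if it vanishes on some Borel
subalgebra.

If the derived group of $G$ is simply connected, then $\varphi$ is
small and is generically a $\bW$-torsor (see \ref{rs}). Hence $\bW$
acts on $\varphi_*\Ql$ and on its stalks $H^*(\cB_\xi)$. This is the
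Springer action, normalized as in \cite{X1,X2}. For arbitrary $G$, let
$G_{sc}$ be the simply connected cover of the derived group. The
variety $\cB_\xi$ depends only on the image of $\xi$ in $\Lg_{sc}^*$,
and we use the action defined by $G_{sc}$. When both definitions apply
they agree, by base change along the linear surjection
$\Lg^*\to\Lg^*_{sc}$. The summand $H^*(\cB_{\xi,\lambda})$ is stable
under $\bW_\lambda$ (see \ref{action}).

\subsection{}\label{main}
Let $M$ be a simple $U_\xi$-module and $B'\in\cB_\xi$. Then $\Ln'$ acts
nilpotently on $M$, so $M/\Ln'M$ is a nonzero $\Lt$-module. Its
weights, for all $B'$, lie in a single orbit of the dot action (see
\ref{support}). Let $\Irr_{\xi,\lambda}$ be the set of isomorphism
classes of $M$ for which this orbit is $\bW\cdot\lambda$. The
centralizer $Z_G(\xi)$ acts on this set. Our main result is the
following.

\begin{thm}
Let $G$ and $p$ be arbitrary, $\xi\in\Lg^*$ and $\lambda\in\Lt^*$. There
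is an isomorphism of $Z_G(\xi)$-modules
$$\Ql[\Irr_{\xi,\lambda}]\cong H^*(\cB_{\xi,\lambda})^{\bW_\lambda}.$$
The right hand side vanishes in odd degrees.
\end{thm}

\begin{coro}
Assume that $\xi$ is nilpotent.

$\mathrm{(i)}$ The sets $\Irr_{\xi,\lambda}$, where $\lambda$ runs
through representatives of the dot orbits in $\Lambda$, are the blocks
of $U_\xi$.

$\mathrm{(ii)}$ For $\lambda\in\Lambda$ we have
$|\Irr_{\xi,\lambda}|=\dim H^*(\cB_\xi)^{\bW_\lambda}$.

$\mathrm{(iii)}$ The number of simple $U_\xi$-modules is
$$n(\xi)=\dim\big(\Ql[\Lambda]\otimes H^*(\cB_\xi)\big)^{\bW}
=\frac1{|\bW|}\sum_{w\in\bW}|\Lambda^w|\sum_i(-1)^i\tr(w,H^i(\cB_\xi)),$$
where $\bW$ acts on $\Lambda$ by the dot action.
\end{coro}

\subsection{}\label{reduction}
It suffices to treat groups with simply connected derived group.
Indeed, we can write $G=\tilde G/C$, where $\tilde G$ is such a group
and $C$ is a central torus. Then $\Lg$ is the quotient of
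$\mathrm{Lie}\,\tilde G$ by $\mathfrak c=\mathrm{Lie}\,C$. Pulling
back $\xi$ and $\lambda$ changes neither $\cB_{\xi,\lambda}$ nor
$\bW_\lambda$, and $Z_{\tilde G}(\xi)$ maps onto $Z_G(\xi)$.

The restricted enveloping algebra of $\mathfrak c$ is semisimple and
central in the reduced enveloping algebra of $\mathrm{Lie}\,\tilde G$
at $\xi$. Thus $U_\xi$ is the direct factor on which $\mathfrak c$ acts
trivially. On a simple module $M$ the algebra $\mathfrak c$ acts by the
restriction of any weight of $M/\Ln'M$. Hence the statements for
$\tilde G$ imply those for $G$. \emph{In sections
\ref{sec-rs}--\ref{sec-proof} we assume that the derived group of $G$
is simply connected.} In particular all $h_\alpha$ are nonzero.

\subsection{}
We use the localization functor $\Loc$ and the global sections functor
$\Gamma$ of \cite{BMR1}, without fixing a central character. We do not
try to obtain an equivalence from them. Instead we compute both
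composites in $K$-theory. In section \ref{sec-loc} we show that
$\Gamma\circ\Loc$ is multiplication by $|\bW|$, so that
$|\bW|^{-1}\Loc\circ\,\Gamma$ is an idempotent. The image of this
idempotent is determined by its leading term. That term can be read
off over the regular semisimple elements (section \ref{sec-rs}), where
small primes cause no difficulty. It is the projector onto the
$\bW$-invariants. The blocks are found in section \ref{sec-blocks}. In
section \ref{sec-K} we pass from $K$-theory to cohomology by a theorem
of Thomason, and in section \ref{sec-proof} we conclude.

In characteristic 0, Ben-Zvi and Nadler \cite{BN} describe $U$-modules
by descent along a monad built from the Weyl group. Our idempotent may
be seen as a $K$-theoretic counterpart of their construction.

\section{Regular semisimple elements}\label{sec-rs}

The results of this section are familiar (compare
\cite{KW,Ja1,X1}). We give the arguments in order to cover all $p$.

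\subsection{}\label{nilp}
We begin with the restriction of $\nu$ to a fibre of $\varphi$.

\begin{lem}
The values of $\nu$ on $\cB_\xi$ lie in one $\bW$-orbit. If $\xi$ is
nilpotent, then $\nu$ vanishes on $\cB_\xi$ and $\cB_\xi$ is connected.
\end{lem}
\begin{proof}
After conjugation, two given points of $\cB_\xi$ are $B$ and
$wBw^{-1}$. The values of $\nu$ at them are $\xi|_\Lt$ and
$w^{-1}(\xi|_\Lt)$. If $\xi$ is nilpotent, one value of $\nu$ is zero,
hence all are, and $\xi$ vanishes on $\Lb+w\Lb$. Write
$w=s_1\cdots s_m$ as a reduced word and put $w_i=s_1\cdots s_i$. The
parabolic subalgebra $w_{i-1}\Lb+w_i\Lb$ lies in $\Lb+w\Lb$. The
corresponding projective lines form a chain in $\cB_\xi$ joining the
two points.
\end{proof}

\subsection{}\label{rs}
Let $\Lt^*_\rs=\{\xi\in\Lt^*\mid\xi(h_\alpha)\neq0\text{ for all
roots }\alpha\}$. We regard $\Lt^*$ as the space of forms on $\Lg$
vanishing on all $e_\alpha$. Put $\tg^*_\rs=\nu^{-1}(\Lt^*_\rs)$ and
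$\Lg^*_\rs=\varphi(\tg^*_\rs)$.

\begin{lem}
$\mathrm{(i)}$ The set $\Lg^*_\rs$ is open, its inverse image is
$\tg^*_\rs\cong G/T\times\Lt^*_\rs$, and $\varphi$ is an \'etale
$\bW$-torsor over it.

$\mathrm{(ii)}$ Every irreducible component of
$\tg^*\times_{\Lg^*}\tg^*$ has dimension $d$ and meets the inverse
image of $\Lg^*_\rs$. In particular $\varphi$ is small.
\end{lem}
\begin{proof}
Let $\xi\in\Lt^*_\rs$ and let $u\in U_B$ have root coordinates
$t_\alpha$, $\alpha>0$. Then $u\xi\in\xi+\Lb^\perp$, and
$(u\xi)(e_\alpha)$ is $\pm\xi(h_\alpha)t_\alpha$ plus a polynomial in
the $t_\beta$ with $\beta$ of smaller height. Hence
$U_B\times\Lt^*_\rs\to\Lt^*_\rs+\Lb^\perp$ is an isomorphism, and
$\tg^*_\rs\cong G/T\times\Lt^*_\rs$. The same computation on tangent
spaces shows that $(gT,\xi)\mapsto g\xi$ is \'etale.

By Lemma \ref{nilp}, $\tg^*_\rs$ is the full inverse image of its
image. For $\xi\in\Lt^*_\rs$ the fibre $\cB_\xi$ is finite and
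$T$-stable, so it consists of the $|\bW|$ Borel subgroups containing
$T$. The action $w(gT,\xi)=(gw^{-1}T,w\xi)$ is free. This proves (i).

The part of $\tg^*\times_{\Lg^*}\tg^*$ where the two Borel subgroups
have relative position $w$ is a vector bundle with fibre
$(\Ln+w\Ln)^\perp$ over a $G$-orbit of dimension $N+l(w)$. The fibre
has dimension $d-N-l(w)$ and contains $\Lt^*_\rs$. This proves (ii).
\end{proof}

\subsection{}\label{action}
Let
$$\bX=\tg^{*(1)}\times_{\Lt^{*(1)}}\Lt^*,$$
where $\Lt^*\to\Lt^{*(1)}$ is the Artin--Schreier covering, given on
points by $\wp$. The closed points of $\bX$ are the triples
$(\xi,B',\lambda)$ with $B'\in\cB_{\xi,\lambda}$. The map
$\bX\to\tg^{*(1)}$ is finite \'etale of degree $p^r$. The map
$\bX\to\Lt^*$ is smooth with irreducible fibres. Hence $\bX$ is smooth
and irreducible of dimension $d$.

Let $\pi:\bX\to\bS$ be the projection. It is projective, and its fibre
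at $\xi$ is
\begin{equation}\label{Xxi}
\bX_\xi=\bigsqcup_{\lambda\in\Lt^*}\cB_{\xi,\lambda}.
\end{equation}
Here and below we ignore Frobenius twists where only points and
$\ell$-adic cohomology are concerned. Let $\bS_\rs$ and $\bX_\rs$ be
the open subsets defined by $\xi\in\Lg^*_\rs$. The group $\bW$ acts
freely on $\bX_\rs$ over $\bS_\rs$, through its action on $\tg^*_\rs$
and the dot action on $\lambda$. Put $\bZ=\bX\times_\bS\bX$, and let
$\bZ_w\subset\bZ$ be the closure of the graph of $w$.

By Lemma \ref{rs}, every component of $\bZ$ has dimension $d$ and meets
$\bX_\rs\times\bX_\rs$. Thus $\pi$ is small, and the action of $\bW$
extends to $\pi_*\Ql$. It induces mutually dual actions on the stalk
$H^*(\bX_\xi)$ and on the costalk
$$\bH=H^*_{\bX_\xi}(\bX).$$
We have $H^j_\bZ(\bX\times\bX)=0$ for $j<2d$, and
$H^{2d}_\bZ(\bX\times\bX)$ has as a basis the classes of the components
of $\bZ$. Let $p_1,p_2$ be the projections of $\bX\times\bX$. By
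\cite[8.6]{CG} we have $H^{2d}_\bZ(\bX\times\bX)\cong\End(\pi_*\Ql)$,
compatibly with restriction to open subsets of $\bS$, and a class
$\gamma$ acts on $\bH$ by
$$\gamma*c=p_{1*}(\gamma\cup p_2^*c).$$
Restricting to $\bS_\rs$, we see that the projector of $\bH$ onto
$\bH^\bW$ is
\begin{equation}\label{eps}
\epsilon(c)=\frac1{|\bW|}\sum_{w\in\bW}[\bZ_w]*c.
\end{equation}

On $\bZ_w$ the two coordinates in $\Lt^*$ are related by the dot action
of $w$. Hence $w$ carries the summand of $H^*(\bX_\xi)$ indexed by
$\lambda$ in (\ref{Xxi}) to the one indexed by $w\cdot\lambda$. The
same argument for $\tg^*$ and $\nu$ shows that
$H^*(\cB_{\xi,\lambda})\subset H^*(\cB_\xi)$ is stable under
$\bW_\lambda$. The natural map $\varphi_*\Ql\to\pi_*\Ql$ is
$\bW$-equivariant, because it is so over the regular semisimple set. So
the two actions of $\bW_\lambda$ on $H^*(\cB_{\xi,\lambda})$ agree, and
in $H^*(\bX_\xi)$ we have
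\begin{equation}\label{orbit}
\Big(\bigoplus_{\mu\in\bW\cdot\lambda}H^*(\cB_{\xi,\mu})\Big)^{\bW}
\cong H^*(\cB_{\xi,\lambda})^{\bW_\lambda}.
\end{equation}

\subsection{}\label{generic}
Let $\xi\in\Lt^*_\rs$. Let $\Psi$ be a system of positive roots and
$\mu\in\wp^{-1}(\xi)$. We denote by $Z(\Psi,\mu)$ the $U_\xi$-module
induced from the character $\mu$ of the Borel subalgebra with roots
$\Psi$. It has dimension $p^N$. Let $\Psi_0$ be our fixed positive
system.

\begin{prop}
The algebra $U_\xi$ is semisimple. Its simple modules are the $p^r$
modules $Z(\Psi_0,\mu)$, $\mu\in\wp^{-1}(\xi)$. Moreover
$Z(w\Psi_0,w\lambda)\cong Z(\Psi_0,w\cdot\lambda)$ whenever
$\wp(w\lambda)=\xi$.
\end{prop}
\begin{proof}
Since $\mu(h_\alpha)^p-\mu(h_\alpha)=\xi(h_\alpha)^p\neq0$, we have
$\mu(h_\alpha)\notin\mathbb F_p$. Let $v$ be the generator of
$Z(\Psi,\mu)$ and let $\alpha$ be simple in $\Psi$. Then
$$e_\alpha e_{-\alpha}^iv=i(\mu(h_\alpha)-i+1)e_{-\alpha}^{i-1}v,$$
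so $e_{-\alpha}^{p-1}v$ generates the module. This vector has weight
$\mu+\alpha$ and is killed by $e_\beta$ for all $\beta\in s_\alpha\Psi$.
Hence $Z(\Psi,\mu)\cong Z(s_\alpha\Psi,\mu+\alpha)$. The last assertion
follows by iteration.

In particular $Z(\Psi_0,\mu)$ is isomorphic to some $Z(-\Psi_0,\mu')$.
It is therefore free of rank one over the restricted enveloping algebra
of the span of the $e_\beta$, $\beta\in\Psi_0$. This is a local
Frobenius algebra, so the vectors killed by these $e_\beta$ form a
line, which must be $\tk v$. Every nonzero submodule contains this
line. Thus $Z(\Psi_0,\mu)$ is simple. It determines $\mu$ as the weight
of its $\Ln$-coinvariants. Finally, $p^r(p^N)^2=\dim U_\xi$.
\end{proof}

\section{Localization}\label{sec-loc}

\subsection{}
Let $\Ln^\circ\subset\Lb^\circ\subset\cO_\cB\otimes\Lg$ be the
subbundles with fibres $\Ln'\subset\Lb'$ at $B'$. Let $\tD$ be the
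quotient of the smash product $\cO_\cB\otimes U$ by the two-sided ideal
$\Ln^\circ(\cO_\cB\otimes U)$. It is the sheaf of $T$-invariant
crystalline differential operators on $G/U_B$. It receives an algebra
homomorphism from $U$, and a central one from the symmetric algebra of
$\Lt$, through $\Lb^\circ/\Ln^\circ$.

We use the following result of \cite[2.3, 3.1.3]{BMR1}. It is an
instance of a theorem on torsors under a torus over a smooth variety,
and holds for all $p$. \emph{The sheaf $\tD$, viewed on $\cB^{(1)}$, is
the direct image under the affine map $\bX\to\cB^{(1)}$ of an Azumaya
algebra $\cA$ of rank $p^{2N}$ on $\bX$.} Here $Z_p$ and $\Lt$ map to
$\cO_\bX$ by the projections of $\bX$ to $\bS$ and $\Lt^*$.

Let $D_\xi(U)$ be the bounded derived category of finitely generated
$U$-modules whose cohomology is supported at $\xi\in\bS$. Let
$D_\xi(\cA)$ and $D_\xi(\bX)$ be the bounded derived categories of
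coherent $\cA$-modules and $\cO_\bX$-modules whose cohomology is
supported on $\bX_\xi$. Supports are set-theoretic. Since $U$ has finite
global dimension and $\pi$ is proper, we have functors
$$\Loc=\cA\otimes^L_U-:D_\xi(U)\to D_\xi(\cA),\qquad
\Gamma=R\Gamma(\bX,-):D_\xi(\cA)\to D_\xi(U).$$
We also have the forgetful functor $\For:D_\xi(\cA)\to D_\xi(\bX)$ and
its left adjoint $\Ind=\cA\otimes_{\cO_\bX}-$.

\subsection{}\label{points}
For a closed point $x=(\xi,B',\lambda)$ of $\bX$, write the fibre of
$\cA$ as $\cA_x=\End(M_x)$. Then $M_x$ is a $U_\xi$-module of dimension
$p^N$.

\begin{lem}
Let $x,x'\in\bX_\rs$ lie over the same $\xi$. Then $M_x$ is simple, and
$M_x\cong M_{x'}$ if and only if $x'\in\bW x$.
\end{lem}
\begin{proof}
As a $\tD$-module, $M_x$ is supported at $B'$. Let
$\mathfrak m\subset\cO_\cB$ be the ideal of this point. An element of
$\Lb'$ differs from a local section of $\Lb^\circ$ by a section of
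$\mathfrak m\otimes\Lg$. Hence $\Lb'$ acts on the nonzero space
$M_x/\mathfrak mM_x$ by $\lambda$.

We may assume that $\xi\in\Lt^*_\rs$ and $B'=wBw^{-1}$. By Proposition
\ref{generic}, $M_x$ is simple, and it is determined by the weight of
its $\Ln'$-coinvariants. So
$M_x\cong Z(w\Psi_0,w\lambda)\cong Z(\Psi_0,w\cdot\lambda)$. On the
other hand, $(\xi,B,w\cdot\lambda)$ is the unique point of $\bW x$
whose Borel subgroup is $B$. The lemma follows.
\end{proof}

\subsection{}\label{GL}
We compute the first composite.

\begin{prop}
The functor $\Gamma\circ\Loc$ acts on $K_0(D_\xi(U))$ as multiplication
by $|\bW|$.
\end{prop}
\begin{proof}
The bundle of Lie algebras $\Ln^\circ$ acts trivially on $\cO_\cB$. By
the Poincar\'e--Birkhoff--Witt theorem, its Chevalley--Eilenberg complex
$$\cdots\to{\textstyle\bigwedge^2}\Ln^\circ\otimes_\tk U\to
\Ln^\circ\otimes_\tk U\to\cO_\cB\otimes_\tk U$$
is a resolution of $\tD$ by sheaves of flat right $U$-modules. It is
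equivariant for the left action of $\Lg$, where $\Lg$ acts on
$\bigwedge^j\Ln^\circ$ through the $G$-equivariant structure and on $U$
by left multiplication.

Let $M$ be a simple $U_\xi$-module. As a complex of sheaves of
$\Lg$-modules, $\Loc M$ is represented by a complex with terms
$\bigwedge^j\Ln^\circ\otimes_\tk M$. Therefore
$$[\Gamma\Loc M]=\sum_{i,j}(-1)^{i+j}
\big[H^i(\cB,{\textstyle\bigwedge^j}\Ln^\circ)\otimes M\big].$$
The tensor product with $M$ is exact, so the right hand side depends
only on the character of the virtual $G$-module
$\sum(-1)^{i+j}H^i(\cB,\bigwedge^j\Ln^\circ)$. Put
$\Delta=\prod_{\alpha>0}(1-e^{-\alpha})$. By Weyl's formula, the Euler
characteristic of the homogeneous bundle with character $f$ is
$\sum_ww(f/\Delta)$. In our case $f=\Delta$, and we obtain $|\bW|$
times the trivial character.
\end{proof}

\subsection{}\label{kernel}
For the second composite we need only generic information.

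\begin{prop}
There is a perfect complex $\cK$ on $\bX\times\bX$, supported on $\bZ$,
with the following properties.

$\mathrm{(i)}$ $\For\Loc\Gamma\Ind(\cG)\cong
p_{1*}(\cK\otimes^L p_2^*\cG)$, functorially in $\cG$.

$\mathrm{(ii)}$ The restriction of $\cK$ to $\bX_\rs\times\bX_\rs$ is
the direct image of a vector bundle of rank $p^{2N}$ on the disjoint
union of the graphs of the elements of $\bW$.
\end{prop}
\begin{proof}
Let $U$ act on the first factor of $\cA\boxtimes\cA$ from the right and
on the second from the left. Put
$$\cK=(\cA\boxtimes\cA)\otimes^L_{U\otimes U^{op}}U.$$
The bimodule $U$ has a finite free resolution, so $\cK$ is represented
by a bounded complex of vector bundles. Applying base change to each
term gives
$p_{1*}(\cK\otimes^L p_2^*\cG)\cong\cA\otimes^L_UR\Gamma(\cA\otimes\cG)$,
which is (i). The left and right actions of $Z_p$ on $U$ agree, so
$\cK$ is supported on $\bZ$.

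Over $\bS_\rs$ the map $\pi$ is finite \'etale, and by Proposition
\ref{generic} the algebra $U$ is separable over $Z_p$. So the vector
bundle $\pi_*\cA$ is locally projective over $U$ there. It follows that
the restriction of $\cK$ is the sheaf $\pi_*\cA\otimes_U\pi_*\cA$ on
the smooth variety $\bX_\rs\times_{\bS_\rs}\bX_\rs$. Its fibre at
$(x,x')$ is $\End(M_x)\otimes_{U_\xi}\End(M_{x'})$, where $\xi=\pi(x)$.
By Lemma \ref{points}, this has dimension $p^{2N}$ if $x'\in\bW x$ and
is zero otherwise.
\end{proof}

\section{The centre and the blocks}\label{sec-blocks}

\subsection{}\label{centre}
Let $Z(U)$ be the centre of $U$ and let $R=H^0(\bX,\cO_\bX)$. Since
$\bX$ is normal and proper over $\bS$, the ring $R$ is the integral
closure of $Z_p$ in the function field of $\bX$. Hence $\bW$ acts on
$R$.

\begin{prop}
The homomorphism $U\to H^0(\bX,\cA)$ restricts to an isomorphism
$Z(U)\cong R^\bW$.
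\end{prop}
\begin{proof}
Let $z\in Z(U)$. By Lemma \ref{points}, $z$ acts on $M_x$ by a scalar
for every $x\in\bX_\rs$, and this scalar is constant on $\bW x$. Since
$\cO_\bX$ is a subbundle of $\cA$, the image of $z$ lies in $R^\bW$.

We obtain a homomorphism $Z(U)\to R^\bW$ of domains finite over $Z_p$.
It is injective on $Z_p$, hence injective. Both rings have rank $p^r$
over $Z_p$: the first by Proposition \ref{generic}, and the second
because $\pi$ has degree $p^r|\bW|$. So they have the same field of
fractions. By Zassenhaus \cite{Za}, the centre of the enveloping algebra
of a finite dimensional Lie algebra in characteristic $p$ is integrally
closed. Hence the two rings are equal.
\end{proof}

\subsection{}\label{support}
Let $M$ be a simple $U_\xi$-module. The ring $Z(U)=R^\bW$ acts on the
cohomology of $\Loc M$ by the central character of $M$. It contains the
polynomial functions of $\lambda\in\Lt^*$ which are invariant under the
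dot action. Hence there is an orbit $\bW\cdot\lambda$ such that
\begin{equation}\label{supp}
\operatorname{supp}\Loc M\subset
\bigsqcup_{\mu\in\bW\cdot\lambda}\cB_{\xi,\mu}.
\end{equation}
The fibre at $B'$ of the $\cO_\cB$-module $\tD\otimes_UM$ is the
$\Lt$-module $M/\Ln'M$. Its weights therefore lie in
$\bW\cdot\lambda$. This justifies the definition in \ref{main}, and
shows that (\ref{supp}) holds for all $M\in\Irr_{\xi,\lambda}$.

\subsection{}\label{blocks}
By Stein factorization, the points of $\Spec R$ over $\xi$ are the
connected components of $\bX_\xi$. In this way $\bW$ acts on
$\pi_0(\bX_\xi)$.

\begin{prop}
For every $\xi\in\Lg^*$, the central character gives a bijection from
the set of blocks of $U_\xi$ to $\pi_0(\bX_\xi)/\bW$.
\end{prop}
\begin{proof}
By Proposition \ref{centre}, $\pi_0(\bX_\xi)/\bW$ is the set of maximal
ideals of $Z(U)$ over $\xi$. That these correspond to the blocks is a
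case of M\"uller's theorem (see \cite{BG}). We recall the argument.

Let $\hat Z_p$ be the completion of $Z_p$ at $\xi$, with maximal ideal
$\mathfrak m$, and let $\hat U=U\otimes_{Z_p}\hat Z_p$. A central
idempotent of $U_\xi$ lifts to an idempotent $f$ of $\hat U$. We have
$f\hat U(1-f)=\mathfrak m f\hat U(1-f)$, so this module is zero by
Nakayama's lemma. Likewise $(1-f)\hat Uf=0$. Thus $f$ is central, and
the blocks of $U_\xi$ correspond to the primitive idempotents of the
centre of $\hat U$. By flatness this centre is
$Z(U)\otimes_{Z_p}\hat Z_p$, which is a product of local rings indexed
by the maximal ideals of $Z(U)$ over $\xi$.
\end{proof}

\section{Some $K$-theory}\label{sec-K}

\subsection{}\label{thomason}
Let $\mathcal C$ be a $\tk$-linear triangulated category with a dg
enhancement, such as those of section \ref{sec-loc}. Take its algebraic
$K$-theory spectrum, invert the Bott element and complete at $\ell$; in
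other words, take its $K(1)$-localization. The homotopy groups of the
result are 2-periodic. We write
$\sK(\mathcal C)=(\pi_0\oplus\pi_1)\otimes\mathbb Q$. This is a
$\mathbb Z/2$-graded $\Ql$-vector space. It is functorial for exact dg
functors, is compatible with pairings, and receives a natural map from
$K_0(\mathcal C)$.

Let $Y$ be a smooth quasi-projective variety and $Z\subset Y$ a closed
subset. We write $\sK_Z(Y)$ for the value of $\sK$ on perfect complexes
supported on $Z$. Thomason \cite[Theorems 4.1 and 4.11]{Th} identifies
this theory with the \'etale topological $K$-theory of \cite{DF}.
Composing with the topological Chern character, we obtain the following
statement. \emph{There is an isomorphism of $\mathbb Z/2$-graded spaces
$$\ch:\sK_Z(Y)\xrightarrow{\sim}H^*_Z(Y),$$
compatible with products, pullbacks and enlargement of supports, which
extends the usual Chern character on $K_0$.}

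In particular $\sK(\Spec\tk)=\Ql$. By Quillen's localization and
d\'evissage theorems, the $K$-theory of $D_\xi(U)$ is a sum of copies
of that of $\tk$, one for each simple module. Hence
\begin{equation}\label{dev}
\sK(D_\xi(U))=K_0(D_\xi(U))\otimes\Ql
=\bigoplus_{\lambda\in\Lt^*/\bW}\Ql[\Irr_{\xi,\lambda}],
\end{equation}
and this space is even. We use $\sK$ rather than $K_0$ because
$\sK(D_\xi(\bX))$ is all of $\bH$. Thus we need to know nothing in
advance about algebraic cycles on $\cB_\xi$.

\subsection{}\label{RR}
We need one case of the Riemann--Roch theorem for $\sK$, and we deduce
it from the classical one. Let $\td$ be the Todd class of $\bX$.

\begin{lem}
For $z\in\sK_{\bX_\xi\times\bX_\xi}(\bX\times\bX)$ we have
$\ch(p_{1*}z)=p_{1*}(\ch(z)\cup p_2^*\td)$ in $\bH$.
\end{lem}
\begin{proof}
By \ref{thomason} and the K\"unneth formula, we may assume that
$z=y'\boxtimes y$ with $y',y\in\sK_{\bX_\xi}(\bX)$. Then
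$p_{1*}z=y'\cdot\chi(y)$, where $\chi:\sK_{\bX_\xi}(\bX)\to\Ql$ is
induced by $R\Gamma$. So we must show that
$\chi(y)=\int\ch(y)\cup\td$.

We may assume that $y$ is supported on one piece $\cB_{\xi,\lambda}$ of
(\ref{Xxi}). The \'etale map $\bX\to\tg^{*(1)}$ restricts to an
isomorphism of this piece onto its image. By excision we may replace
$\bX$ by $\tg^{*(1)}$. This is a vector bundle over $\cB^{(1)}$, so it
is open in a projective bundle $\mathbb P$ over $\cB^{(1)}$. The support
is projective, so we may replace $\tg^{*(1)}$ by $\mathbb P$ and then
forget the support. Now $H^*(\mathbb P)$ is spanned by Chern characters
of vector bundles. Hence $\sK(\mathbb P)$ is spanned by vector bundles,
for which the formula is the Hirzebruch--Riemann--Roch theorem.
\end{proof}

\subsection{}\label{azumaya}
The next lemma is a case of the invariance of rational $K$-theory under
twisting by an Azumaya algebra (compare \cite{TV}).

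\begin{lem}
The map $\For:\sK(D_\xi(\cA))\to\sK(D_\xi(\bX))$ is an isomorphism. Its
inverse is $y\mapsto\Ind([\cA]^{-1}y)$.
\end{lem}
\begin{proof}
Classes of rank zero in $K_0(\bX)$ are nilpotent. So the class of a
nonzero vector bundle is invertible in $K_0(\bX)\otimes\mathbb Q$. This
ring acts on both spaces. The composite $\For\circ\Ind$ is
multiplication by $[\cA]$. Since $\cA$ is Azumaya, the $\cA$-bimodule
$\cA\otimes_{\cO_\bX}\cA$ is isomorphic to
$\cA\otimes_{\cO_\bX}\mathcal P$ for some vector bundle $\mathcal P$ of
rank $p^{2N}$, with $\cA$ acting on the first factor on both sides.
Hence $\Ind\circ\For$ is multiplication by $[\mathcal P]$. Both
composites are invertible, and the lemma follows.
\end{proof}

\section{Irreducible representations and Springer fibres}\label{sec-proof}

\subsection{}\label{iso}
Fix $\xi\in\Lg^*$. By \ref{thomason} and \ref{azumaya}, the map
$\ch\circ\For$ identifies $\sK(D_\xi(\cA))$ with $\bH$. Recall the
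projector $\epsilon$ from (\ref{eps}).

\begin{prop}
The map $[M]\mapsto\epsilon\,\ch(\For\Loc M)$ is an isomorphism
$$K_0(D_\xi(U))\otimes\Ql\xrightarrow{\sim}\bH^\bW.$$
\end{prop}
\begin{proof}
By Proposition \ref{GL} and (\ref{dev}), the operator
$\Gamma\circ\Loc$ on $\sK(D_\xi(U))$ is the scalar $|\bW|$. Hence
$e=|\bW|^{-1}\Loc\circ\,\Gamma$ is an idempotent operator on
$\sK(D_\xi(\cA))=\bH$, and $\Loc$ is an isomorphism from
$K_0(D_\xi(U))\otimes\Ql$ onto $e\bH$.

By Proposition \ref{kernel} (i) and Lemmas \ref{RR} and \ref{azumaya},
we have
$$e(c)=\frac1{|\bW|}\,p_{1*}\Big(\ch(\cK)\cup
p_2^*\big(\td\cup\ch(\cA)^{-1}\cup c\big)\Big),\qquad c\in\bH,$$
where $\ch(\cK)\in H^*_\bZ(\bX\times\bX)$. This class has no terms of
degree less than $2d$. Its term of degree $2d$ is determined by its
restriction to $\bX_\rs\times\bX_\rs$, which meets every component of
$\bZ$. By Proposition \ref{kernel} (ii), this term is
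$p^{2N}\sum_w[\bZ_w]$. The term of degree 0 of
$\td\cup\ch(\cA)^{-1}$ is $p^{-2N}$. Comparing with (\ref{eps}), we see
that $e-\epsilon$ strictly raises the cohomological degree, while
$\epsilon$ preserves it.

Put $u=\epsilon e+(1-\epsilon)(1-e)$. Then $u-1$ strictly raises the
degree, so $u$ is invertible. Also $ue=\epsilon e=\epsilon u$. Hence
$u$ maps $e\bH$ isomorphically onto $\epsilon\bH=\bH^\bW$. On $e\bH$ it
coincides with $\epsilon$. The proposition is proved.
\end{proof}

\subsection{}
We can now prove the results stated in \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
The isomorphism of Proposition \ref{iso} commutes with the action of
$Z_G(\xi)$, and its image lies in even degrees. By (\ref{dev}) and
(\ref{Xxi}), both sides are direct sums indexed by the dot orbits in
$\Lt^*$. By (\ref{supp}), the isomorphism respects these
decompositions. Using (\ref{orbit}), we see that
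$\Ql[\Irr_{\xi,\lambda}]$ is isomorphic to the dual of
$H^*(\cB_{\xi,\lambda})^{\bW_\lambda}$. A permutation representation is
isomorphic to its dual, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main}]
Let $\xi$ be nilpotent. By Lemma \ref{nilp}, $\cB_{\xi,\lambda}$ is the
connected variety $\cB_\xi$ if $\lambda\in\Lambda$, and is empty
otherwise. Thus $\pi_0(\bX_\xi)=\Lambda$, with the dot action. Now (i)
follows from \ref{support} and \ref{blocks}, and (ii) is the theorem.
Summing over the orbits in $\Lambda$ gives the first equality of (iii).
The second holds because the invariants lie in even degrees.
\end{proof}

\section{Classical Lie algebras in characteristic 2}

In this section $p=2$ and $\xi$ is nilpotent.

\subsection{}
Let $G$ be simply connected of type $B$, $C$ or $D$. Consider the pairs
$(\mathrm c,\cF)$ consisting of a nilpotent orbit in $\Lg^*$ and an
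irreducible equivariant local system on it. The Springer correspondence
$\gamma'$ of \cite{X1} is a bijection from these pairs to the
irreducible representations of $\bW$. On the nilpotent cone,
$\varphi_*\Ql$ is the sum of the complexes
$\gamma'(\mathrm c,\cF)\otimes IC(\bar{\mathrm c},\cF)$, suitably
shifted. Corollary \ref{main} becomes
$$|\Irr_{\xi,\lambda}|=\sum_{(\mathrm c,\cF)}
\dim\gamma'(\mathrm c,\cF)^{\bW_\lambda}\,
\sum_i\dim\mathcal H^i_\xi\,IC(\bar{\mathrm c},\cF),
\qquad\lambda\in\Lambda.$$
The representations $\gamma'(\mathrm c,\cF)$ are given by the symbols
of \cite[sections 9 and 10]{X2}.

\subsection{}\label{thm-sp}
Let $G=Sp(V)$, where $V$ has dimension $2n$ and symplectic form
$\beta$. We use the notation of \cite[2.7]{X2}. If $\xi=\tr(X-)$ with
$X\in\End(V)$, then
$$\beta_\xi(v,v')=\beta(Xv,v')+\beta(v,Xv')=\beta(T_\xi v,v')$$
defines an alternating form $\beta_\xi$ and an endomorphism $T_\xi$,
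both depending only on $\xi$. For nilpotent $\xi$, the endomorphism
$T_\xi$ is nilpotent and its Jordan blocks occur in pairs.

\begin{thm}
Suppose that the Jordan blocks of $T_\xi$ have sizes
$\mu_1,\mu_1,\ldots,\mu_s,\mu_s$. Then $\mathfrak{sp}(2n)$ has exactly
$$(\mu_1+1)(\mu_2+1)\cdots(\mu_s+1)$$
irreducible representations with $2$-character $\xi$.
\end{thm}
\begin{proof}
Write $\bW=E\rtimes S_n$, where $E$ is the group of sign changes. We
have $\Lambda=\mathbb F_2^n$ and $\rho\in X(T)$. Translation by $\rho$
carries the dot action on $\Lambda$ to the permutation action of
$S_n=\bW/E$. By Corollary \ref{main}, $n(\xi)$ depends only on the
$S_n$-module $H^*(\cB_\xi)^E$.

We show that this module depends only on $\beta_\xi$. The map
$b:\eta\mapsto\beta_\eta$ is a linear surjection from $\Lg^*$ to the
space of alternating forms on $V$. If $\eta\in\Lt^*_\rs$ has coordinates
$x_1,\ldots,x_n$, then the $x_i$ are distinct and are the roots of the
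Pfaffian of $t\beta-\beta_\eta$. Hence the $S_n$-torsor
$\tg^*_\rs/E\to\Lg^*_\rs$ is the torsor of orderings of these roots. It
is thus pulled back under $b$ from an open set of alternating forms. The
complex $(\varphi_*\Ql)^E$ is the intermediate extension of the
associated local system. Intermediate extension commutes with smooth
pullback, so $(\varphi_*\Ql)^E$, with its $S_n$-action, is a pullback
under $b$. This proves the claim.

We have $\beta(T_\xi^iv,v)=0$ for all $i$ and $v$, since $\beta$ and
$\beta_\xi$ are alternating. So the cyclic subspaces for $T_\xi$ are
isotropic. Let $m$ be the largest size of a Jordan block, and choose
$v,v'$ with $\beta(T_\xi^{m-1}v,v')\neq0$. The cyclic subspaces of $v$
and $v'$ are in perfect duality and their sum splits off orthogonally.
By induction $V=V_+\oplus V_-$, where $V_\pm$ are $T_\xi$-stable
Lagrangian subspaces and $T_\xi$ has Jordan type
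$(\mu_1,\ldots,\mu_s)$ on $V_+$. Let $X'$ be $T_\xi$ on $V_+$ and zero
on $V_-$, and put $\xi'=\tr(X'-)$. Then $\xi'$ is nilpotent and
$\beta_{\xi'}=\beta_\xi$. Hence $n(\xi)=n(\xi')$.

The Jordan decomposition of $V_+$ defines a Levi subgroup
$L=\prod GL(\mu_j)$, and $\xi'$ is fixed by its connected centre. A
generic cocharacter of this torus gives
$\Lg=\mathfrak u^-\oplus\Ll\oplus\mathfrak u^+$ and a
$\mathbb Z$-grading of $U_{\xi'}$. The corresponding triangular
decomposition has middle factor $U_{\xi'}(\Ll)$. Taking the head of the
module induced from $\Ll\oplus\mathfrak u^+$ is then a bijection from
the simple $U_{\xi'}(\Ll)$-modules to the simple $U_{\xi'}$-modules
(see \cite{HN}). The restriction of $\xi'$ to $\Ll$ is regular
nilpotent, so its Springer fibre is a point. By Corollary \ref{main}
for $L$, the number $n(\xi')$ is the number of orbits of
$\prod S_{\mu_j}$ on $\mathbb F_2^n$. This is $\prod(\mu_j+1)$.
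\end{proof}

\section{Complement}

\subsection{}
Suppose that $\xi$ is regular nilpotent, so that $\cB_\xi$ is a point.
Then Corollary \ref{main} says that, in every characteristic, each
block of $U_\xi$ has exactly one simple module. At the other extreme,
$H^*(\cB_0)$ is the regular representation of $\bW$, and we recover the
classical count of $p^r$ restricted simple modules.

\subsection{}
Our method gives neither an equivalence of categories nor the
dimensions of the individual simple modules. For small $p$ the
dimensions behave differently from the case $p>h$. For example, let
$G=SL(2)$, $p=2$, and let $\xi$ be regular nilpotent. Then $\Lg$ is a
Heisenberg algebra with centre $\tk h_\alpha$. The two blocks of
$U_\xi$ are given by $h_\alpha=0$ and $h_\alpha=1$. Each has one simple
module, as predicted, but their dimensions are $1$ and $2$. Every
nonzero $\cA$-module supported on $\bX_\xi$ has even dimension, so the
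first simple module is not in the image of $\Gamma$. Thus $\Gamma$ is
surjective on Grothendieck groups only after tensoring with
$\mathbb Q$.

\end{document}
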